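\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\id}{id}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\tH}{\widetilde{\mathcal{H}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\QQQ}{\mathrm{Q}}
\newcommand{\HHH}{\mathrm{H}}

\title[Rotation numbers of random words]{Rotation numbers of random words and non-equivalence with SCL}
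\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the largest rotation number of a random word of length $n$, taken over all actions of a non-abelian free group on the circle, has order exactly $\sqrt n\,(\log n)^{3/4}$. The stable commutator length of the same word has order $n/\log n$. Thus all circle actions together detect only about the square root of the generic stable commutator length. We deduce that quasimorphisms coming from circle actions determine the stable commutator length of no acylindrically hyperbolic group, even up to a constant factor. The same holds for the stable mixed commutator length when the quotient group is amenable. We also find the sharp order in the Milnor--Wood inequality for random doubles of free groups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quasimorphisms from actions on the circle}
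A \emph{homogeneous quasimorphism} on a group $G$ is a function $\mu\colon G\to\RR$ that is additive on cyclic subgroups and has finite \emph{defect}
\[
 D(\mu)=\sup_{g,h\in G}|\mu(gh)-\mu(g)-\mu(h)|.
\]
By Bavard duality, these functions compute the stable commutator length $\scl_G$. The oldest example comes from dynamics. Let $\h=\Homeo_+(S^1)$, where $S^1=\RR/\ZZ$, and let $\tH$ be the group of lifts of elements of $\h$ to $\RR$. Poincar\'e's translation number $\tau\colon\tH\to\RR$ is a homogeneous quasimorphism of defect $1$, so every homomorphism $G\to\tH$ gives a lower bound for $\scl_G$. In this paper, we determine how good the best of these bounds is for a typical element of a free group.

Let $F$ be the free group with basis $a_1,\dots,a_r$, where $r\geq2$, and set $S=\{a_1^{\pm1},\dots,a_r^{\pm1}\}$.

\begin{definition}[extremal rotation number]
For a homomorphism $\rho\colon F\to\tH$, let $\tau_\rho$ be $\tau\circ\rho$ minus the homomorphism $F\to\RR$ that agrees with $\tau\circ\rho$ on $S$. For $w\in F$, we set
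\[
 R(w)=\sup_{\rho}|\tau_\rho(w)|.
\]
\end{definition}

If $w\in[F,F]$, then $R(w)=\sup_\rho\tau(\rho(w))$, and
\begin{equation}\label{eq:Rscl}
 R(w)\leq 2\scl_F(w).
\end{equation}
The problem of finding the possible rotation numbers of a word was put forward by Calegari and Walker \cite{CW11}. Inequality \eqref{eq:Rscl} is sharp in several important cases. For the boundary word of a surface, equality expresses the sharpness of the Milnor--Wood inequality \cite{Mil,Woo}. Equality also holds when $w$ rationally bounds an immersed surface in a hyperbolic surface with fundamental group $F$ \cite{Cal09}. Moreover, Heuer \cite{Heu} showed that circle actions suffice to prove the optimal bound $\scl_F(w)\geq1/2$ for every non-trivial $w\in[F,F]$.

For a random $w\in[F,F]$ of length $n$, the value $\scl_F(w)$ has order $n/\log n$ \cite{CW13}. For a single action $\rho$, the central limit theorem of \cite{BH,CM} gives fluctuations of $\tau_\rho$ of order $\sqrt n$. In the definition of $R(w)$, however, the action is chosen after $w$, and from an infinite-dimensional family. As far as we know, the order of $R(w)$ was known only to lie between these two rates.

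We say that a sequence of events holds \emph{with overwhelming probability} if the $n$-th event fails with probability $O(n^{-q})$ for every $q>0$. Our main result is the following.

\begin{theorem}[generic extremal rotation number]\label{thm:main}
Let $w$ be a random element of $F$ in one of the following models:
\begin{enumerate}[$(1)$]
 \item a product of $n$ independent uniform elements of $S$;
 \item a uniform reduced word of length $n$;
 \item a uniform reduced word of length $n$ in $[F,F]$, where $n$ is even.
\end{enumerate}
Then, for a constant $C$ depending only on $r$, the inequalities
\[
 C^{-1}\sqrt n\,(\log n)^{3/4}\leq R(w)\leq C\sqrt n\,(\log n)^{3/4}
\]
hold with overwhelming probability.
\end{theorem}

The exponent $3/4$ is the one found by Leighton and Shor \cite{LS} for minimax matchings of random points in a square. We explain the connection in Subsection~\ref{subsec:outline}.

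\subsection{Applications to SCL and to the Milnor--Wood inequality}
Let $N$ be a normal subgroup of $G$, and let $\QQQ(N)^G$ be the space of homogeneous quasimorphisms on $N$ invariant under conjugation by $G$. Suppose that the real Euler class of $\rho\colon G\to\h$ is pulled back from $G/N$. Maruyama, Matsushita and Mimura \cite{MMM} attached to such a $\rho$ an element $\nu_\rho\in\QQQ(N)^G$ of defect at most $1$ (Theorem~\ref{thm:MMM}). With it they proved that $\scl_G$ and the stable mixed commutator length $\scl_{G,N}$ are not bi-Lipschitz equivalent for a closed surface group of genus at least $2$ and its commutator subgroup. For later work on this comparison, see \cite{KKMMM}.

For $x\in[G,N]$, let $R_{G,N}(x)$ be the supremum of $|\nu_\rho(x)|$ over all such $\rho$. Then $R_{G,N}\leq2\scl_{G,N}$. It is natural to ask whether this construction recovers $\scl_{G,N}$ up to a constant factor, and whether all invariant quasimorphisms are combinations of the $\nu_\rho$. To include infinite combinations, we set
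\[
 \mathcal{C}(G,N)=\{\mu\in\QQQ(N)^G \mid |\mu|\leq M\cdot R_{G,N}\text{ on $[G,N]$ for some }M\geq0\}.
\]
This space contains the invariant homomorphisms, the linear span of the $\nu_\rho$, and their integrals against finite signed measures. Both questions have negative answers.

\begin{theorem}[non-equivalence for acylindrically hyperbolic groups]\label{thm:noneq}
Let $G$ be an acylindrically hyperbolic group, and let $N$ be a normal subgroup such that $G/N$ has no non-abelian free subgroup. For instance, $N$ may be $G$ or $[G,G]$.
\begin{enumerate}[$(1)$]
 \item There exist $C>0$ and elements $x_n\in[N,N]$, for all large even $n$, such that
 \[
  R_{G,N}(x_n)\leq C\sqrt n\,(\log n)^{3/4}
  \quad\text{and}\quad
  \scl_{G,N}(x_n)\geq\scl_G(x_n)\geq\frac{n}{C\log n}.
 \]
 \item The space $\mathcal{C}(G,N)$ has infinite codimension in $\QQQ(N)^G$.
\end{enumerate}
\end{theorem}

The second application concerns Euler numbers. For a non-trivial $w\in[F,F]$, let $G_w=F*_{\langle w\rangle}F$ be the double of $F$ along $w$. Closed surface groups of positive even genus are of this form. We have $\HHH_2(G_w;\ZZ)\cong\ZZ$, and evaluating the Euler class of $\rho\colon G_w\to\h$ on a generator gives an integer $\eu(\rho)$. The generator has Gromov norm $8\scl_F(w)$ (see \cite{Cal08,HL}), so the Milnor--Wood inequality reads $|\eu(\rho)|\leq4\scl_F(w)$. For random $w$ this bound has order $n/\log n$. The true maximum is much smaller.

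\begin{theorem}[sharp Milnor--Wood inequality for random doubles]\label{thm:MW}
Let $w$ be as in model $(3)$ of Theorem~\textup{\ref{thm:main}}. For a constant $C$ depending only on $r$, the following hold with overwhelming probability.
\begin{enumerate}[$(1)$]
 \item Every $\rho\colon G_w\to\h$ satisfies $|\eu(\rho)|\leq C\sqrt n\,(\log n)^{3/4}$.
 \item Every integer of absolute value at most $C^{-1}\sqrt n\,(\log n)^{3/4}$ equals $\eu(\rho)$ for some $\rho\colon G_w\to\h$.
\end{enumerate}
\end{theorem}

\subsection{Outlined proof of Theorem~\ref{thm:main}}\label{subsec:outline}
We regard $\rho\mapsto\tau_\rho(w)$ as a random process indexed by all actions. By concentration of measure, it suffices to estimate the expectation of its supremum.

In Section~\ref{sec:prelim}, we use a stationary measure as the coordinate on the circle. This normalization is taken from Deroin, Kleptsyn, Navas and Parwani \cite{DKNP}. It makes the generators uniformly Lipschitz and turns random orbits into martingales. We call the resulting representations \emph{harmonic}. Harmonicity is a non-linear constraint, because it involves both the generators and their inverses. In Section~\ref{sec:construction}, we show that one generator of a harmonic representation can nevertheless be prescribed freely on an interval.

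Section~\ref{sec:aux} is the core of the paper. We follow the orbits of one point under two harmonic representations, driven by the same letters. Their distance can cross an integer only because the representations differ. As a result, the variance of $\tau_\rho(w)-\tau_\sigma(w)$ behaves like $n$ times the \emph{first} power of a distance between $\rho$ and $\sigma$. We prove such estimates from above and from below, without any mixing assumption.

We are thus led to a ball of Lipschitz functions, equipped with the square root of an integral distance. The same metric space governs the Leighton--Shor theorem. In Section~\ref{sec:upper}, we prove the upper bound by Talagrand's chaining method \cite{Tal}. In Section~\ref{sec:lower}, we prove the lower bound by Gaussian comparison, using a tree of tent functions of the kind used for matching problems in \cite{Tal}. Theorems~\ref{thm:noneq} and \ref{thm:MW} are proved in Section~\ref{sec:app}, and Section~\ref{sec:remarks} contains further remarks.

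\section{Preliminaries}\label{sec:prelim}
Until the end of Section~\ref{sec:lower}, the letters $c$ and $C$ denote positive constants that depend only on $r$ and may change from line to line. We write $T_t(x)=x+t$, and $\|x\|$ for the distance from $x\in\RR$ to $\ZZ$. We set
\[
 \Lambda(n)=\sqrt n\,(\log n)^{3/4}.
\]
For the inequalities of Azuma--Hoeffding, McDiarmid and Sudakov--Fernique, see \cite{Ver}.

\subsection{Bavard duality and invariant quasimorphisms}
Let $\QQQ(G)$ be the space of homogeneous quasimorphisms on $G$. The defect makes $\QQQ(G)/\HHH^1(G;\RR)$ a Banach space (see \cite{Cal}). Bavard's theorem \cite{Bav} states that evaluation at $x\in[G,G]$ is a functional of norm $2\scl_G(x)$ on this space.

The function $\scl_{G,N}$ on $[G,N]$ is the stabilized word length with respect to the commutators $[g,y]$ with $g\in G$ and $y\in N$. It satisfies $\scl_G\leq\scl_{G,N}$, and $|\mu|\leq2D(\mu)\scl_{G,N}$ on $[G,N]$ for every $\mu\in\QQQ(N)^G$ \cite{KKMM}. The next two theorems are used only for the applications.

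\begin{theorem}[{\cite[Construction~3.4 and Theorem~3.6]{MMM}}]\label{thm:MMM}
Let $\rho\colon G\to\h$ have real Euler class in the image of $\HHH^2(G/N;\RR)$. Then there is $\nu_\rho\in\QQQ(N)^G$ with $D(\nu_\rho)\leq1$, whose coboundary represents the real bounded Euler class of $\rho|_N$, such that
\[
 \nu_\rho([g_1,y_1]\cdots[g_k,y_k])=-\tau\Bigl([\widetilde{\rho(g_1)},\widetilde{\rho(y_1)}]\cdots[\widetilde{\rho(g_k)},\widetilde{\rho(y_k)}]\Bigr)
\]
for all $g_i\in G$ and $y_i\in N$. Here the tildes denote arbitrary lifts to $\tH$.
\end{theorem}

The construction involves auxiliary choices, but the formula shows that they do not affect the values on $[G,N]$.

\begin{theorem}[{\cite[Random Rigidity Theorem]{CW13}}]\label{thm:CW}
Let $w$ be as in model $(3)$ and let $\epsilon>0$. Then, with overwhelming probability,
\[
 \left|\scl_F(w)\frac{\log n}{n}-\frac{\log(2r-1)}{6}\right|\leq\epsilon.
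\]
\end{theorem}

\subsection{Harmonic representations}
We use the following standard facts (see \cite{Ghy}). For $f\in\tH$, the function $f(x)-x$ has oscillation at most $1$ and stays within $1$ of $\tau(f)$. The function $\tau$ is continuous and invariant under semi-conjugacy. It is a homomorphism on every subgroup of $\tH$ that preserves a probability measure on $S^1$.

Conjugation by $x\mapsto-x$ changes the sign of $\tau$, so $R(w)=\sup_\rho\tau_\rho(w)$. Each $\tau_\rho$ is conjugation invariant, vanishes on $S$ and has defect at most $1$. Hence
\begin{equation}\label{eq:lip}
 |R(usv)-R(uv)|\leq1\qquad(u,v\in F,\ s\in S).
\end{equation}

\begin{definition}[harmonic representation]
A homomorphism $\rho\colon F\to\tH$ is \emph{harmonic} if, for every $x\in\RR$,
\begin{equation}\label{eq:harm}
 \frac1{2r}\sum_{s\in S}\rho(s)(x)=x
 \quad\text{and}\quad
 \max_{s\in S}|\rho(s)(x)-x|\leq2.
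\end{equation}
Let $\cA$ be the set of harmonic representations.
\end{definition}

It is enough to verify the first condition up to an additive constant. The constant then vanishes, because
\begin{equation}\label{eq:area}
 \int_0^1(f(x)-x)\,dx+\int_0^1(f^{-1}(x)-x)\,dx=0\qquad(f\in\tH).
\end{equation}
Indeed, the two integrals compute, with opposite signs, the signed area per period between the graph of $f$ and the diagonal. The second condition in \eqref{eq:harm} holds if $\rho(a_i)(0)\in[0,1]$ for all $i$.

\begin{lemma}[cf.\ \cite{DKNP}]\label{lem:harm}
For every $\rho\colon F\to\tH$, there is $\sigma\in\cA$ with $\tau_\sigma=\tau_\rho$.
\end{lemma}

\begin{proof}
If $\rho$ preserves a probability measure on $S^1$, then $\tau_\rho=0$, and we take $\sigma$ to be trivial. Otherwise, let $\nu$ be a probability measure on $S^1$ that is stationary for the uniform measure on $S$. It has no atoms, since the atoms of maximal mass would form a finite invariant set. The distribution function $h$ of the lift of $\nu$ to $\RR$ is therefore continuous and non-decreasing, and it commutes with $T_1$. Stationarity reads
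\[
 h(y)-h(x)=\frac1{2r}\sum_{s\in S}\bigl(h(\rho(s)(y))-h(\rho(s)(x))\bigr).
\]
In particular, $h(x)=h(y)$ implies $h(\rho(s)(x))=h(\rho(s)(y))$ for every $s$. Hence $\sigma(s)\circ h=h\circ\rho(s)$ defines a representation $\sigma\colon F\to\tH$ with $\tau_\sigma=\tau_\rho$. By the displayed identity and \eqref{eq:area}, it satisfies the first condition in \eqref{eq:harm}. Finally, we compose each $\sigma(a_i)$ with an integer translation so that $\sigma(a_i)(0)\in[0,1]$. This changes neither that condition nor $\tau_\sigma$.
\end{proof}

Let $s_1,s_2,\dots$ be independent uniform elements of $S$, and set $w_t=s_t\cdots s_1$. Let $X_0$ be uniform on $[0,1]$ and independent of the letters. For $\rho\in\cA$ and $X_t=\rho(w_t)(X_0)$, condition \eqref{eq:harm} has the following consequences.
\begin{enumerate}
 \item[(H1)] Each $\rho(s)$ with $s\in S$ is $2r$-Lipschitz.
 \item[(H2)] The sequence $(X_t)$ is a martingale with increments bounded by $2$.
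 \item[(H3)] Each $X_t$ is uniformly distributed modulo $1$.
\end{enumerate}
Both (H1) and (H3) hold because the lengths of the $2r$ images of an interval average to the length of that interval.

\subsection{Reduction to an expectation}

\begin{lemma}\label{lem:conc}
Let $f\colon F\to\RR$ be such that $|f(usv)-f(uv)|$ is bounded over $u,v\in F$ and $s\in S$. Suppose that $p_1\Lambda(n)\leq\EE f(w_n)\leq p_2\Lambda(n)$ for all large $n$, where $0\leq p_1\leq p_2$. Then, for every $\epsilon>0$ and in each of the three models,
\[
 (p_1-\epsilon)\Lambda(n)\leq f(w)\leq(3p_2+\epsilon)\Lambda(n)
\]
holds with overwhelming probability.
\end{lemma}

\begin{proof}
Let $n$ be large and $n\leq m\leq4n$, so that $\Lambda(n)\leq\Lambda(m)\leq3\Lambda(n)$. By McDiarmid's inequality, the conclusion fails for $w=w_m$ with probability at most $2\exp(-c'(\log n)^{3/2})$, where $c'>0$ depends on $f$ and $\epsilon$. This settles model (1). It also allows us to condition on any event whose probability is at least a fixed negative power of $n$.

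The word length $|w_t|$ moves by $\pm1$, and it increases with conditional probability at least $3/4$. Hence $\PP(|w_{4n}|\geq n)\geq1/2$, and some $m\in[n,4n]$ satisfies $\PP(|w_m|=n)\geq1/(8n)$. Given $|w_m|=n$, the element $w_m$ is uniform on the sphere of radius $n$, by the symmetry of the Cayley tree. This settles model (2). For even $n$, the proportion of this sphere lying in $[F,F]$ is at least $cn^{-r/2}$ \cite[Theorem~1]{Sha}. This settles model (3).
\end{proof}

From now until the proof of Theorem~\ref{thm:main}, we assume that $n=L^2$ for a large integer $L$. We cut $(s_1,\dots,s_n)$ into consecutive blocks $B_1,\dots,B_L$ of length $L$. For a block $B=(s_1,\dots,s_L)$ and $\rho\in\cA$, we set
\[
 m_\rho(B)=\int_0^1\bigl(\rho(s_L\cdots s_1)(x)-x\bigr)\,dx,
 \qquad
 Z_\rho=\sum_{i=1}^Lm_\rho(B_i).
\]
By (H2) and the inequalities of Azuma--Hoeffding and Jensen,
\begin{equation}\label{eq:azuma}
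 \EE\,m_\rho(B_i)=0
 \quad\text{and}\quad
 \EE\,e^{\lambda m_\rho(B_i)}\leq e^{2\lambda^2L}\qquad(\lambda\in\RR).
\end{equation}

\begin{lemma}\label{lem:blocks}
We have $\EE\sup_{\rho\in\cA}|\tau_\rho(w_n)-Z_\rho|\leq C\sqrt n$. In particular,
\[
 \Bigl|\EE R(w_n)-\EE\sup_{\rho\in\cA}Z_\rho\Bigr|\leq C\sqrt n.
\]
\end{lemma}

\begin{proof}
Each $m_\rho(B_i)$ is within $1$ of the translation number of its block, and $D(\tau)=1$. Hence $|\tau(\rho(w_n))-Z_\rho|\leq2L$. Moreover, $|\tau_\rho(w_n)-\tau(\rho(w_n))|$ is at most twice the sum of the absolute values of the $r$ exponent sums of $w_n$. This bound does not depend on $\rho$, and its expectation is at most $C\sqrt n$. The last assertion follows from Lemma~\ref{lem:harm}.
\end{proof}

\section{Construction of harmonic representations}\label{sec:construction}
We write $a=a_1$ and $b=a_2$.

\begin{proposition}[prescribing a generator]\label{prop:prescribe}
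There exists $\eta>0$ with the following property. Let $\varphi\in\tH$ be the identity on $[1/5,1]$, and assume that $\varphi$ and $\varphi^{-1}$ are $(1+\eta)$-Lipschitz. Then there is $\rho\in\cA$ such that
\begin{enumerate}[$(1)$]
 \item $\rho(a)=\varphi$ on $[0,1/5]$;
 \item $\rho(a)(x)\geq x$ for $x\in[1/5,1]$;
 \item $\rho(a_i)=\id$ for $i\geq3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix an irrational $\theta\in(1/3,2/3)$. Fix also a non-trivial $\alpha\in\tH$ that is the identity on $[0,2/3]$ and satisfies $\alpha(x)\geq x$ everywhere. On $\ell^2(S^1)$, taken with respect to the counting measure, consider the self-adjoint operator
\[
 Pv(x)=\tfrac14\bigl(v(x+\theta)+v(x-\theta)+v(\alpha(x))+v(\alpha^{-1}(x))\bigr).
\]
We claim that $\|P\|_{\mathrm{op}}<1$. Otherwise there are non-negative unit vectors $v_k$ with $\langle Pv_k,v_k\rangle\to1$. They are almost invariant under $T_\theta$ and $\alpha$. A weak limit of the probability measures $\sum_xv_k(x)^2\delta_x$ is then invariant under both maps. This is impossible, since $T_\theta$ preserves only the Lebesgue measure and $\alpha$ does not preserve it. We choose $\eta$ with $(1+\eta)\|P\|_{\mathrm{op}}<1$.

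Let $\mathcal{M}$ be the set of non-decreasing functions $h\colon\RR\to\RR$ that commute with $T_1$ and satisfy $h(0)=0$. It is convex, and it is compact for pointwise convergence. For $h\in\mathcal{M}$, put
\[
 \Xi h(x)=\tfrac14\bigl(h(x+\theta)+h(x-\theta)+\varphi(h(\alpha(x)))+\varphi^{-1}(h(\alpha^{-1}(x)))\bigr).
\]
The map $h\mapsto\Xi h-\Xi h(0)$ is a continuous self-map of $\mathcal{M}$. By the Schauder--Tychonoff theorem, some $h\in\mathcal{M}$ satisfies
\begin{equation}\label{eq:fixed}
 \Xi h=h+\mathrm{const}.
\end{equation}
The jump function $j(x)=h(x+)-h(x-)$ on $S^1$ is non-negative and summable, so it lies in $\ell^2(S^1)$. By \eqref{eq:fixed}, we have $j\leq(1+\eta)Pj$. Therefore $j=0$, and $h$ is continuous.

All four terms of $\Xi h$ are non-decreasing. By \eqref{eq:fixed}, each of them increases on any interval by at most four times as much as $h$ does. In particular, if $h$ is constant on an interval, then it is constant on the images of that interval under $T_\theta^{\pm1}$ and $\alpha^{\pm1}$. Hence there are $\beta,\bar\alpha\in\tH$ with
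\[
 \beta\circ h=h\circ T_\theta\quad\text{and}\quad\bar\alpha\circ h=h\circ\alpha.
\]
The intervals $[0,2/3]$ and $[\theta,\theta+2/3]$ cover $[0,1]$, so $1\leq5h(2/3)$. Thus $\bar\alpha$ is the identity on $[0,1/5]$, and it commutes with $\varphi$. Also $\bar\alpha(x)\geq x$ for all $x$.

Set $\rho(a)=\varphi\bar\alpha$, $\rho(b)=\beta$, and $\rho(a_i)=\id$ for $i\geq3$. Then (1)--(3) hold, and $\rho(a)^{-1}=\varphi^{-1}\bar\alpha^{-1}$. Since $h$ is surjective, \eqref{eq:fixed} gives the first condition in \eqref{eq:harm} up to a constant, which vanishes by \eqref{eq:area}. The second condition holds because $\rho(a)(0)=0$ and $\rho(b)(0)=h(\theta)\in[0,1]$.
\end{proof}

\begin{construction}\label{construction}
Set $\kappa=\min\{\eta/2,1/10\}$, and define $\varphi_0\in\tH$ by
\[
 \varphi_0(x)=
 \begin{cases}
  x-\kappa x & 0\leq x\leq1/10,\\
  x-\kappa(1/5-x) & 1/10\leq x\leq1/5,\\
  x & 1/5\leq x\leq1.
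 \end{cases}
\]
Let $J=[(1-\kappa)/20,1/20]$. Let $\cL$ be the set of $1$-periodic $(\kappa/2)$-Lipschitz functions that vanish outside $J+\ZZ$. Every $\psi\in\cL$ satisfies $|\psi|\leq\kappa^2/80$, and the slopes of $\varphi_0+\psi$ lie in $[1-3\kappa/2,1+\kappa]$. Hence $\varphi_0+\psi$ and its inverse are $(1+2\kappa)$-Lipschitz. For each $\psi\in\cL$, we fix a representation $\rho_\psi\in\cA$ given by Proposition~\ref{prop:prescribe} for $\varphi=\varphi_0+\psi$.
\end{construction}

\section{The auxiliary lemmas}\label{sec:aux}
For $\rho\in\cA$, define $V_\rho\colon S^1\to\RR^{S}$ by $V_\rho(x)=(\rho(s)(x)-x)_{s\in S}$. For $p\in\{2,\infty\}$, let $d_p(\rho,\sigma)$ be the $L^p$-norm of $V_\rho-V_\sigma$, where $\RR^S$ carries the Euclidean norm.

\begin{lemma}[upper estimate for increments]\label{lem:up}
Let $\rho\in\cA$.
\begin{enumerate}[$(1)$]
 \item Let $M>0$, $\sigma\in\cA$ and $\lambda\in[0,1]$ satisfy $\lambda^2L\,d_\infty(\rho,\sigma)\leq M$. Then, for a constant $C_M$ depending only on $M$,
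 \[
  \EE\exp\bigl(\lambda(Z_\sigma-Z_\rho)\bigr)\leq\exp\bigl(C_M\lambda^2n\,d_2(\rho,\sigma)\bigr).
 \]
 \item For $\delta\in[0,1]$, we have
 \[
  \EE\exp\Bigl(\sup_{\sigma\in\cA,\ d_\infty(\rho,\sigma)\leq\delta}Z_\sigma-Z_\rho\Bigr)\leq\exp(C\delta n).
 \]
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove a common estimate for $\sigma\in\cA$, $\delta\in[0,1]$ and $\lambda\in[0,2]$. Let $X_0=Y_0$ be uniform on $[0,1]$, and set
\[
 X_{t+1}=\rho(s_{t+1})(X_t),\qquad Y_{t+1}=\sigma(s_{t+1})(Y_t)+\delta,\qquad\Delta_t=Y_t-X_t.
\]
Put $g(x)=\delta+\max_{s\in S}|\sigma(s)(x)-\rho(s)(x)|$ and $Q=\sum_{t<L}g(X_t)$. Note that $g\leq5$. We claim that, for an absolute constant $C_0$,
\begin{equation}\label{eq:super}
 \EE\exp(\lambda\Delta_L-C_0\lambda^2Q)\leq\exp(C_0\lambda\delta L).
\end{equation}

Let $\Psi$ be the function that equals $e^{\lambda k}$ at each integer $k$ and is affine between consecutive integers. By convexity, $\Psi(z)\geq e^{\lambda z}$. Condition on the past up to time $t$, and take $k\in\ZZ$ with $\Delta_t\in[k,k+1]$. With $s=s_{t+1}$, we have $\Delta_{t+1}=\zeta+\xi$, where
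\[
 \zeta=\sigma(s)(Y_t)-\sigma(s)(X_t),\qquad\xi=\sigma(s)(X_t)-\rho(s)(X_t)+\delta.
\]
Since $\sigma(s)$ is increasing and commutes with $T_1$, we have $\zeta\in[k,k+1]$. By \eqref{eq:harm}, the conditional means of $\zeta$ and $\xi$ are $\Delta_t$ and $\delta$. Also $|\xi|\leq g(X_t)$.

Let $\ell$ be the affine function that agrees with $\Psi$ on $[k,k+1]$. Its slope is $O(\lambda e^{\lambda k})$. On $[k-5,k+6]$, the slopes of $\Psi$ and $\ell$ differ by $O(\lambda^2e^{\lambda k})$. Here the implied constants are absolute. Since $\Psi(\zeta)=\ell(\zeta)$, we obtain
\[
 \Psi(\Delta_{t+1})\leq\ell(\zeta+\xi)+C_0\lambda^2e^{\lambda k}g(X_t)
\]
for a suitable $C_0$. As $e^{\lambda k}\leq\Psi(\Delta_t)$, the conditional expectation of $\Psi(\Delta_{t+1})$ is at most
\[
 \Psi(\Delta_t)\bigl(1+C_0\lambda\delta+C_0\lambda^2g(X_t)\bigr).
\]
Hence $\Psi(\Delta_t)\exp\bigl(-C_0\lambda\delta t-C_0\lambda^2\sum_{i<t}g(X_i)\bigr)$ is a supermartingale starting at $1$. This proves \eqref{eq:super}.

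To show (1), take $\delta=0$. By the Cauchy--Schwarz inequality and \eqref{eq:super} applied to $2\lambda$,
\[
 \EE\,e^{\lambda\Delta_L}\leq\bigl(\EE\,e^{4C_0\lambda^2Q}\bigr)^{1/2}.
\]
Since $0\leq\lambda^2Q\leq M$, we have $e^{4C_0\lambda^2Q}\leq1+C_M\lambda^2Q$. By (H3), $\EE Q\leq L\,d_2(\rho,\sigma)$. Now $m_\sigma(B_1)-m_\rho(B_1)$ is the average of $\Delta_L$ over $X_0$. Jensen's inequality and the independence of the $L$ blocks give (1).

To show (2), define $Z_\rho^\delta$ in the same way as $Z_\rho$, with $T_\delta\circ\rho(s)$ in place of $\rho(s)$ for every letter $s\in S$. If $d_\infty(\rho,\sigma)\leq\delta$, then $Z_\sigma\leq Z_\rho^\delta$ by monotonicity. Applying \eqref{eq:super} with $\sigma=\rho$ and $\lambda=1$, we get $\EE\,e^{\Delta_L}\leq e^{2C_0\delta L}$. As before, this yields $\EE\exp(Z_\rho^\delta-Z_\rho)\leq e^{2C_0\delta n}$.
\end{proof}

We know little about $\rho_\psi$ apart from one generator on one interval. The next lemma shows that this is enough to separate the representations.

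\begin{lemma}[lower estimate for increments]\label{lem:low}
Let $\psi_1,\psi_2\in\cL$ and $\rho_i=\rho_{\psi_i}$. For $\omega>0$, set $E=\{x\in J\mid|\psi_1(x)-\psi_2(x)|\geq\omega\}$. Then
\[
 \EE\bigl(m_{\rho_1}(B_1)-m_{\rho_2}(B_1)\bigr)^2\geq cL\omega\Leb(E)-5.
\]
\end{lemma}

\begin{proof}
Put $f_i=\rho_i(a)-\id$ and $g_i=\rho_i(a)^{-1}-\id$. For $x\in J$ and $y\in\RR$, set
\[
 M(x,y)=\max\{|f_2(y)-f_1(x)|,\ |g_2(y)-g_1(x)|\}.
\]
We claim that, for some $c_1>0$ depending only on $r$,
\begin{equation}\label{eq:sep}
 M(x,y)\geq c_1\bigl(\|y-x\|+|\psi_1(x)-\psi_2(x)|\bigr).
\end{equation}
We may assume that $y\in[0,1]$. The point $x/(1-\kappa)$ lies in $[1/20,1/10]$, where both $\psi_i$ vanish. Hence
\[
 g_1(x)=g_2(x)=\frac{\kappa x}{1-\kappa}\in\Bigl[\frac\kappa{20},\frac\kappa{18}\Bigr].
\]
We distinguish four cases.
\begin{itemize}
 \item Let $y\in[0,(1-\kappa)/10]$. This interval contains $x$, and $g_2$ has slope at least $\kappa/2$ on it. Hence $M(x,y)\geq\kappa|y-x|/2$.
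 \item Let $y\in[(1-\kappa)/10,1/10]$. Then $g_2(y)=\kappa(1/5-y)/(1+\kappa)\geq\kappa/11$, so $M(x,y)\geq\kappa/11-\kappa/18$.
 \item Let $y\in[1/10,1/5]$. Then $f_2(y)+g_2(y)=-\kappa^2(1/5-y)/(1+\kappa)\leq0$, whereas $f_1(x)+g_1(x)=\kappa^2x/(1-\kappa)+\psi_1(x)\geq3\kappa^2/80$. Hence $M(x,y)\geq3\kappa^2/160$.
 \item Let $y\in[1/5,1]$. Then $g_2(y)\leq0$, so $M(x,y)\geq\kappa/20$.
\end{itemize}
In all cases $M(x,y)\geq c\|y-x\|$. Moreover, by (H1),
\[
 |\psi_1(x)-\psi_2(x)|=|f_1(x)-f_2(x)|\leq M(x,y)+C\|y-x\|.
\]
This proves \eqref{eq:sep}.

Now let $X_t=\rho_1(w_t)(X_0)$ and $\Delta_t=\rho_2(w_t)(X_0)-X_t$. By (H2), $(\Delta_t)$ is a martingale starting at $0$. Define a convex function $\Phi$ by
\[
 \Phi(0)=\Phi'(0)=0,\qquad\Phi''(z)=(\|z\|+\omega)^{-2}.
\]
The integral of $\Phi''$ over a period is at most $2/\omega$, so $\Phi(z)\leq(2z^2+1)/\omega$. The remainder
\[
 \Phi(z+z')-\Phi(z)-\Phi'(z)z'
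\]
is always non-negative. If $|z'|\geq c_1(\|z\|+\omega)$, then it is at least $c_1^2/(2(1+c_1)^2)$. Indeed, within distance $c_1(\|z\|+\omega)$ of $z$ we have $\Phi''\geq(1+c_1)^{-2}(\|z\|+\omega)^{-2}$.

Suppose that $X_t\in E+\ZZ$. By \eqref{eq:sep}, one of the choices $s_{t+1}=a^{\pm1}$ gives $|\Delta_{t+1}-\Delta_t|\geq c_1(\|\Delta_t\|+\omega)$. Summing the remainders over $t$ and using (H3), we obtain
\[
 \frac{2\,\EE\Delta_L^2+1}{\omega}\geq\EE\,\Phi(\Delta_L)\geq c\sum_{t<L}\PP(X_t\in E+\ZZ)=cL\Leb(E).
\]
Finally, $\Delta_L$ is within $2$ of $m_{\rho_2}(B_1)-m_{\rho_1}(B_1)$. Thus $\Delta_L^2\leq2(m_{\rho_2}(B_1)-m_{\rho_1}(B_1))^2+8$, and the lemma follows.
\end{proof}

\section{The upper bound}\label{sec:upper}
The following lemma is a version of Talagrand's ellipsoid theorem \cite{Tal}. We include a proof because we need to control two distances at once.

\begin{lemma}\label{lem:nets}
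There are a constant $C_1$, finite sets $\cA_k\subset\cA$ with $\log|\cA_k|\leq C_12^k$, and maps $\pi_k\colon\cA\to\cA_k$ for $k\geq0$, such that every $\rho\in\cA$ satisfies
\[
 d_\infty(\rho,\pi_k\rho)\leq C_12^{-k}\quad\text{for all $k$,}\qquad
 \sum_{k\geq0}\bigl(2^kd_2(\rho,\pi_k\rho)\bigr)^2\leq C_1.
\]
\end{lemma}

\begin{proof}
Write $V_\rho=\sum_{j\geq0}V_j$, where $V_0$ is the mean and $V_j$ is the part of the Fourier series with frequencies $2^{j-1}\leq|m|<2^j$. Then $V_j$ lies in a fixed Euclidean space of dimension $2r\cdot2^j$. Put $e_j=2^j\|V_j\|_{L^2}$. By \eqref{eq:harm} and (H1), the function $V_\rho$ and its derivative are bounded by $C$. Hence $\sum_je_j^2\leq C$.

Let $\epsilon_k$ be the least number in $2^{\ZZ}$ that is at least
\[
 2^{-k/2}+\sum_{j\geq0}2^{-|j-k|/2}e_j.
\]
By Young's convolution inequality, $\sum_k\epsilon_k^2\leq C$. By definition,
\begin{equation}\label{eq:env}
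 \|V_j\|_{L^2}\leq2^{-j+|j-k|/2}\epsilon_k.
\end{equation}
For fixed $k$, we attach the following data to $\rho$.
\begin{enumerate}[(a)]
 \item The number $\epsilon_k$. It has at most $C(k+1)$ possible values.
 \item For each $j\leq k$, the cell containing $V_j$ in a fixed partition of the ball \eqref{eq:env} into sets of diameter at most $2^{j-2k}\epsilon_k$. The ratio of the radius to this diameter is $2^{5(k-j)/2}$, so $\exp(C2^j(k-j+1))$ cells suffice.
 \item The integer vectors $\lfloor2^kV_\rho(i2^{-k})\rfloor$ for $0\leq i<2^k$. The first has norm at most $C2^k$, and consecutive ones differ by at most $C$.
\end{enumerate}
Altogether the data take at most $\exp(C2^k)$ values. Let $\cA_k$ contain one representation for each value that occurs, and let $\pi_k\rho$ be the one with the same data as $\rho$.

The bound on $d_\infty$ follows from (c). By (a), (b) and \eqref{eq:env},
\[
 d_2(\rho,\pi_k\rho)\leq\sum_{j\leq k}2^{j-2k}\epsilon_k+2\sum_{j>k}2^{-j+(j-k)/2}\epsilon_k\leq C2^{-k}\epsilon_k.\qedhere
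\]
\end{proof}

\begin{proposition}\label{prop:upper}
We have $\EE\sup_{\rho\in\cA}Z_\rho\leq C\Lambda(n)$.
\end{proposition}

\begin{proof}
Take $K$ with $2^K\leq L<2^{K+1}$, and write
\begin{equation}\label{eq:chain}
 Z_\rho=Z_{\pi_0\rho}+\sum_{k=1}^K(Z_{\pi_k\rho}-Z_{\pi_{k-1}\rho})+(Z_\rho-Z_{\pi_K\rho}).
\end{equation}
The supremum of the first term has expectation at most $C\sqrt n$, by \eqref{eq:azuma} and $|\cA_0|\leq C$. For the last term, we apply Lemma~\ref{lem:up}~(2) with $\delta=C_12^{-K}$ to each element of $\cA_K$. By Jensen's inequality,
\[
 \EE\sup_\rho(Z_\rho-Z_{\pi_K\rho})\leq\log|\cA_K|+C\delta n\leq C\sqrt n.
\]

It remains to treat the sum. For $1\leq k\leq K$, let $\mathcal{P}_k$ be the set of pairs $(\sigma,\sigma')\in\cA_{k-1}\times\cA_k$ with $d_\infty(\sigma,\sigma')\leq3C_12^{-k}$. It contains every pair $(\pi_{k-1}\rho,\pi_k\rho)$, and $|\mathcal{P}_k|\leq\exp(C2^k)$. For a pair in $\mathcal{P}_k$, set
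\[
 \lambda=\lambda_k(\sigma,\sigma')=\left(\frac{2^k}{n\,d_2(\sigma,\sigma')+L}\right)^{1/2}.
\]
Then $\lambda\leq1$ and $\lambda^2L\,d_\infty(\sigma,\sigma')\leq3C_1$. Hence Lemma~\ref{lem:up}~(1) gives
\[
 \EE\exp\bigl(\lambda(Z_{\sigma'}-Z_\sigma)\bigr)\leq\exp(C2^k).
\]
Let $U$ be the maximum of $0$ and of all the numbers $2^{-k}\lambda_k(\sigma,\sigma')(Z_{\sigma'}-Z_\sigma)$. By Markov's inequality and the union bound, $\PP(U>t)\leq\sum_{k\geq1}\exp((C-t)2^k)$ for $t>0$. Therefore $\EE U\leq C$.

For $\rho\in\cA$, put $t_k=2^kd_2(\rho,\pi_k\rho)$. By the definition of $U$, the sum in \eqref{eq:chain} is at most
\[
 U\sum_{k=1}^K\bigl(n(t_k+2t_{k-1})+2^kL\bigr)^{1/2}\leq CU\sqrt n\,\Bigl(1+\sum_{k=0}^Kt_k^{1/2}\Bigr).
\]
By H\"older's inequality and Lemma~\ref{lem:nets},
\[
 \sum_{k=0}^Kt_k^{1/2}\leq(K+1)^{3/4}\Bigl(\sum_kt_k^2\Bigr)^{1/4}\leq C(\log n)^{3/4}
\]
uniformly in $\rho$. This completes the proof.
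\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:lower}
We first select a finite family in $\cL$ indexed by the leaves of a tree. Set $M_k=\lceil\exp(8^k/16)\rceil$ and $\mathcal{T}_K=\prod_{k=1}^K\{1,\dots,M_k\}$.

\begin{lemma}\label{lem:tree}
For every $K\geq1$, there is a family $(\psi_v)_{v\in\mathcal{T}_K}$ in $\cL$ with the following property. If $v$ and $v'$ first differ in the $k$-th coordinate, then $|\psi_v-\psi_{v'}|\geq cK^{-1/2}8^{-k}$ on a subset of $J$ of measure at least $c$.
\end{lemma}

\begin{proof}
After rescaling, it suffices to construct $2$-Lipschitz functions on $[0,1]$ that vanish at the endpoints and have this property. Put $\epsilon=1/(2\sqrt K)$. The intervals of \emph{level $k$} are the $8^k$ intervals $[i8^{-k},(i+1)8^{-k}]$. The \emph{tent} on an interval $I$ is the function equal to the distance to $\partial I$ on $I$ and to $0$ elsewhere.

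We define functions $f_k$, depending only on $(v_1,\dots,v_k)$, starting from $f_0=0$. Assume that $f_{k-1}$ is $2$-Lipschitz, is affine on the intervals of level $k$, and satisfies $\int(f_{k-1}')^2\leq(k-1)\epsilon^2$. This integral is at most $1/4$. So we can select $8^k/2$ intervals of level $k$ on which $|f_{k-1}'|\leq1$.

Choose $M_k$ assignments of signs to the selected intervals, any two of which differ on at least $8^k/8$ intervals. This can be done greedily: by Hoeffding's inequality, each choice excludes a proportion at most $\exp(-8^k/16)$ of all assignments. We obtain $f_k$ from $f_{k-1}$ by adding $\pm\epsilon$ times the tent on each selected interval, with the signs of the $v_k$-th assignment. The derivative of the added function is orthogonal to $f_{k-1}'$. Hence $f_k$ satisfies the inductive assumptions. We set $\psi_v=f_K$.

Suppose that $v$ and $v'$ first differ in the $k$-th coordinate. On the middle half of each interval where their signs differ, the two functions $f_k$ differ by at least $\epsilon8^{-k}/2$. These middle halves have total measure at least $1/16$. The later levels change the difference by at most $\epsilon\sum_{j>k}8^{-j}\leq\epsilon8^{-k}/4$.
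\end{proof}

\begin{proposition}\label{prop:lower}
For large $L$, we have $\EE\sup_{\psi\in\cL}Z_{\rho_\psi}\geq c\Lambda(n)$.
\end{proposition}

\begin{proof}
Let $K$ be the largest integer with $8^K\leq L^{1/10}$. Then $K\geq c\log n$, and $H=\log|\mathcal{T}_K|$ satisfies $1\leq H\leq CL^{1/10}$. Take $(\psi_v)$ from Lemma~\ref{lem:tree} and write $\rho_v=\rho_{\psi_v}$. The vectors
\[
 \xi_i=\bigl(m_{\rho_v}(B_i)\bigr)_{v\in\mathcal{T}_K}\qquad(1\leq i\leq L)
\]
are independent, identically distributed and centered. Their sum is $(Z_{\rho_v})_v$. Let $\gamma_1,\dots,\gamma_L$ be centered Gaussian vectors with the same covariance as $\xi_1$, independent of each other and of the $\xi_i$. Set $\Gamma=\sum_i\gamma_i$.

We first bound $\EE\max_v\Gamma_v$ from below. Suppose that $v$ and $v'$ first differ in the $k$-th coordinate. Since $LK^{-1/2}8^{-K}\to\infty$, Lemmas~\ref{lem:low} and \ref{lem:tree} give
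\[
 \EE(\Gamma_v-\Gamma_{v'})^2\geq cnK^{-1/2}8^{-k}.
\]
Take independent standard Gaussian variables $g_{(v_1,\dots,v_k)}$ indexed by the initial segments, and set $\Gamma'_v=\sum_{k=1}^K8^{-k/2}g_{(v_1,\dots,v_k)}$. For the same $v$ and $v'$, we have $\EE(\Gamma'_v-\Gamma'_{v'})^2\leq3\cdot8^{-k}$. Choosing the coordinates of $v$ greedily, one after another, we get
\[
 \EE\max_v\Gamma'_v\geq c\sum_{k=1}^K8^{-k/2}\sqrt{\log M_k}\geq cK.
\]
The Sudakov--Fernique inequality now yields
\begin{equation}\label{eq:gauss}
 \EE\max_v\Gamma_v\geq c\sqrt n\,K^{-1/4}\cdot K\geq c\Lambda(n).
\end{equation}

Next we compare the two sums by Lindeberg's replacement method with a smoothed maximum, as in \cite{Cha}. Put $\beta=H/L$ and $\Theta(x)=\beta^{-1}\log\sum_ve^{\beta x_v}$. Then
\[
 \max_vx_v\leq\Theta(x)\leq\max_vx_v+L.
\]
The third derivative of $\Theta$ in a direction $z$ is $\beta^2$ times the third central moment of $v\mapsto z_v$ for a probability measure on $\mathcal{T}_K$. Its absolute value is therefore at most $8\beta^2\|z\|_\infty^3$.

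By \eqref{eq:azuma}, each coordinate of $\xi_i$ or $\gamma_i$ exceeds $t$ in absolute value with probability at most $2e^{-t^2/(8L)}$. The union bound gives
\[
 \EE\|\xi_i\|_\infty^3+\EE\|\gamma_i\|_\infty^3\leq C(LH)^{3/2}.
\]
We replace the $\xi_i$ by the $\gamma_i$ one at a time. At each step, the Taylor terms of order at most two have equal expectations. Hence
\[
 \Bigl|\EE\,\Theta\Bigl(\sum_i\xi_i\Bigr)-\EE\,\Theta(\Gamma)\Bigr|\leq CL\beta^2(LH)^{3/2}=CL^{1/2}H^{7/2}\leq CL.
\]
Thus $\EE\max_vZ_{\rho_v}\geq\EE\max_v\Gamma_v-C\sqrt n$, and \eqref{eq:gauss} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
By Lemma~\ref{lem:blocks} and Propositions~\ref{prop:upper} and \ref{prop:lower},
\[
 c\Lambda(n)\leq\EE R(w_n)\leq C\Lambda(n)
\]
for all large squares $n$. For general $n$ and $L=\lfloor\sqrt n\rfloor$, we have $|R(w_n)-R(w_{L^2})|\leq2L$ by \eqref{eq:lip}. Hence the same estimate holds for all large $n$. By \eqref{eq:lip} again, Lemma~\ref{lem:conc} applies to $f=R$, and the theorem follows.
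\end{proof}

\section{Proofs of Theorems~\ref{thm:noneq} and \ref{thm:MW}}\label{sec:app}

\begin{lemma}\label{lem:embed}
Let $G$ and $N$ be as in Theorem~\textup{\ref{thm:noneq}}, and let $F$ have rank $2$. Then there are a homomorphism $\iota\colon F\to N$ and $M>0$ such that $\scl_F(w)\leq M\scl_G(\iota(w))$ for every $w\in[F,F]$.
\end{lemma}

\begin{proof}
By \cite[Theorem~1.2]{Osi} and \cite[Theorem~2.24]{DGO}, the group $G$ has a hyperbolically embedded subgroup $F_0\times K_0$, where $F_0$ is free of rank $2$ and $K_0$ is finite. Since $F_0$ does not embed in $G/N$, the normal subgroup $N\cap F_0$ of $F_0$ is non-trivial, and hence not cyclic. Every non-cyclic subgroup of a torsion-free hyperbolic group contains a free group of rank $2$ that is malnormal in the ambient group \cite[Theorem~C]{Kap}. We take such a subgroup $\iota(F)\leq N\cap F_0$, malnormal in $F_0$.

Hull and Osin \cite[Corollaries~1.8 and 1.9]{HO} showed that the stable commutator length of a subgroup is at most a constant multiple of that of the ambient group in two cases: for hyperbolically embedded subgroups, and for finitely generated malnormal subgroups of free groups. The same is clear for a retract. We apply these facts to the chain $\iota(F)\leq F_0\leq F_0\times K_0\leq G$.
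\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:noneq}}]
Take $\iota$ from Lemma~\ref{lem:embed}. For $\rho$ as in Theorem~\ref{thm:MMM}, lift $\rho\circ\iota$ to $\widetilde\rho\colon F\to\tH$. That theorem gives $\nu_\rho(\iota(w))=-\tau(\widetilde\rho(w))$ for $w\in[F,F]$. Hence $R_{G,N}(\iota(w))\leq R(w)$. Let $x_n=\iota(w)$ with $w$ as in model (3). By Theorems~\ref{thm:main} and \ref{thm:CW}, the inequalities in (1) hold with overwhelming probability. This proves (1).

Suppose that (2) fails. Then the preimage of $\mathcal{C}(G,N)$ under the restriction $\QQQ(G)\to\QQQ(N)^G$ has a finite-dimensional complement. Let $\mu_1,\dots,\mu_d$ be a basis of this complement. Since $w_n$ and $w_n^{-1}$ have the same law, $\EE\,\mu_j(\iota(w_n))=0$. So Lemma~\ref{lem:conc} applies to $\mu_j\circ\iota$ with $p_1=p_2=0$. We may therefore choose the $x_n$ in (1) so that also $|\mu_j(x_n)|\leq\Lambda(n)$ for all $j$.

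It follows that $\sup_n|\mu(x_n)|/\Lambda(n)<\infty$ for every $\mu\in\QQQ(G)$. By the uniform boundedness principle and Bavard duality, $\scl_G(x_n)/\Lambda(n)$ is bounded. This contradicts the lower bound in (1).
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:MW}}]
A homomorphism $\rho\colon G_w\to\h$ lifts on the two factors to $\rho_1,\rho_2\colon F\to\tH$ with $\rho_1(w)=T_k\circ\rho_2(w)$ for an integer $k$. Conversely, every such pair defines a homomorphism $G_w\to\h$. For a suitable choice of the generator of $\HHH_2(G_w;\ZZ)$, we have $\eu(\rho)=k$. Hence
\[
 |\eu(\rho)|=|\tau(\rho_1(w))-\tau(\rho_2(w))|\leq2R(w).
\]

Now let $k$ be an integer with $|k|<2R(w)$. Choose an irrational $t$ such that $t$ and $t+k$ lie in $(-R(w),R(w))$. The smooth diffeomorphisms form a dense convex subset of $\tH$, and $\tau$ is continuous. So there are smooth representations $\rho_1,\rho_2$ with $\tau(\rho_1(w))=t+k$ and $\tau(\rho_2(w))=t$. By Denjoy's theorem, we can conjugate them in $\tH$ so that $\rho_1(w)=T_{t+k}$ and $\rho_2(w)=T_t$. The resulting action of $G_w$ has Euler number $k$. Both assertions now follow from Theorem~\ref{thm:main}.
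\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsection{Dividing by the defect}
In Bavard duality, one may divide by the actual defect of $\nu_\rho$, which can be less than $1$. This does not affect Theorem~\ref{thm:noneq}~(1). If $\rho(N)$ preserves a probability measure, then $\nu_\rho$ is a homomorphism. Otherwise, by \cite{Bur}, there is $k\geq1$ such that the real bounded Euler class of $\rho|_N$ has norm $1/(2k)$ and is $1/k$ times the class of another circle action of $N$. Hence $D(\nu_\rho)\geq1/(2k)$ and $|\nu_\rho(\iota(w))|\leq R(w)/k$ for $w\in[F,F]$. Therefore $|\nu_\rho(\iota(w))|/(2D(\nu_\rho))\leq R(w)$.

\subsection{Other finitely generated groups}
Let $G$ be a quotient of $F$, and restrict the supremum defining $R(w)$ to lifts of circle actions of $G$. The upper bound in Theorem~\ref{thm:main} still holds, with the same constant for all $G$. Some assumption is needed for the lower bound, since $G$ may have no non-trivial action on the circle.

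The representations $\rho_\psi$ are trivial on $a_3,\dots,a_r$. Hence our proof gives the lower bound whenever the retraction $F\to\langle a_1,a_2\rangle$ that kills the other generators factors through $G$. This includes closed orientable surface groups of genus at least $2$, with their standard generators suitably ordered.

\subsection{Two questions}
Our proof shows that $R(w_n)/\EE R(w_n)\to1$ in probability. It does not show that $\EE R(w_n)/\Lambda(n)$ converges, and we leave this open. We also do not know whether $\scl_F$ is bounded above by some function of $R$ on $[F,F]$. By Theorems~\ref{thm:main} and \ref{thm:CW}, a non-decreasing function with this property must grow at least like $R^2/(\log R)^{5/2}$.

\end{document}
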